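# Exact asymptotics and the Wulff shape for finite clusters in supercritical long-range percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider long-range percolation on $\mathbb Z^d$, $d\ge2$, with connection probabilities decaying like $\|x\|^{-d\alpha}$. For $\alpha>1+1/d$ and high edge density, Jorritsma, Komjáthy and Mitsche found the order of the logarithmic tail of finite clusters and the order of the second-largest cluster in a box. We obtain both quantities with their exact constants, throughout the supercritical phase, and prove that a large finite cluster has a deterministic Wulff shape. We also find the exact tail rate in a finite box, which can be as small as half the infinite-volume rate. For $1<\alpha\le 1+1/d$ we compute the infinite-volume rate explicitly.

## 1. Introduction

### 1.1 The model

Fix $d\ge2$, $\alpha>1$, $p\in(0,1]$ and $\beta>0$ with $p\wedge\beta<1$. Each pair $\{x,y\}\subset\mathbb Z^d$ is an open edge, independently, with probability
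$$q(x-y)=p\,\big(1\wedge\beta/\|x-y\|\big)^{d\alpha}<1 .$$
Throughout, the model is **supercritical**: it still percolates for some smaller value of $p$. For $\alpha\ne2$ this is equivalent to the existence of an infinite cluster, by [Ber, Pei]. We do not use that equivalence.

Let $\mathcal C_V(x)$ be the cluster of $x$ in the graph induced on $V$, and let $\mathcal C(x)=\mathcal C_{\mathbb Z^d}(x)$. Put
$$\theta=\mathbb P(|\mathcal C(0)|=\infty),\qquad \zeta=\frac{d-1}{d}.$$
Let $\Lambda_n$ be the lattice cube centred at the origin with side $N$ and $n=N^d$ vertices. Its two largest clusters are $\mathcal C_n^{(1)}$ and $\mathcal C_n^{(2)}$, and $\mathcal C_n(0)=\mathcal C_{\Lambda_n}(0)$. We write $|\cdot|$ for cardinality or Lebesgue measure. In statements about percolation, a subset of $\mathbb R^d$ stands for its set of lattice points.

### 1.2 Previous results

The main theorem of Jorritsma, Komjáthy and Mitsche [JKM1] assumes that $\alpha>1+1/d$, and that $\beta$ is large or $p(1\wedge\beta)^{d\alpha}$ is close to $1$. It states that
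$$-\log\mathbb P\big(|\mathcal C_n(0)|\ge k,\ 0\notin\mathcal C_n^{(1)}\big)=\Theta(k^\zeta)$$
when $n=\infty$ or $k\le n(\log n)^{-2/\zeta}$. It also states that $|\mathcal C_n^{(2)}|=\Theta((\log n)^{1/\zeta})$ with probability at least $1-n^{-\delta}$, and that $|\mathcal C_n^{(1)}|/n\to\theta$. The authors conjecture that the density assumption is unnecessary. Their companion papers [JKM2, JKM3] give the order $k^{2-\alpha}$ for $\alpha<1+1/d$ and study the boundary case $\alpha=1+1/d$.

Since then, Bäumler [Bäu] has proved that large boxes contain a cluster of density close to $\theta$ throughout the supercritical phase. Moreno Alonso and Komjáthy [MK] have proved stretched-exponential decay of finite clusters throughout the supercritical phase for $1<\alpha<2$, on transitive graphs of polynomial growth. Diskin, Easo, Radhakrishnan, Sudakov and Tassion [DERST] have proved decay of isoperimetric order for Bernoulli percolation on all locally finite transitive graphs.

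For nearest-neighbour percolation, the exact rate and the limit shape are due to Alexander, Chayes and Chayes [ACC] in the plane and to Cerf [Cer] in higher dimensions. See [HR] for consequences for maximal finite clusters. To my knowledge, neither the exact rate nor a limit shape for finite clusters was known in the long-range model, even at high density.

### 1.3 New results

Call $U\subset V$ **sealed in $V$** if no open edge joins $U$ to $V\setminus U$. Let $\mathrm{Sep}(V,A,t)$ be the event that some set sealed in $V$ differs from $A\cap V$ in at most $t$ lattice points. This event is decreasing and depends only on the edges inside $V$.

Let $\alpha>1+1/d$. For a unit vector $\nu$, put $H_\nu=\{x:x\cdot\nu\le0\}$ and define the surface tension
$$\tau(\nu)=\inf_K\ \lim_{\delta\downarrow0}\ \liminf_{\ell\to\infty}\ -\ell^{1-d}\log\mathbb P\big(\mathrm{Sep}(\ell K,H_\nu,\delta\ell^d)\big).\tag{1}$$
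Here $K$ ranges over closed unit cubes centred at $0$ with a face normal to $\nu$, and $\ell$ is real. The limit in $\delta$ is increasing. Lemma 8 shows that $\tau$ is bounded away from $0$ and $\infty$. Define
$$W=\{x:x\cdot\nu\le\tau(\nu)\text{ for all }\nu\},\qquad \kappa=d\,|W|^{1/d}\theta^{-\zeta},\qquad\kappa_j=2^{-j/d}\kappa .$$
Let $W_*$ be the dilate of $W$ with volume $1/\theta$. For finite $\Gamma\subset\mathbb Z^d$, let $\Delta(\Gamma)$ be the infimum over $z\in\mathbb R^d$ of the bounded-Lipschitz distance between the probability measures
$$|\Gamma|^{-1}\sum_{x\in\Gamma}\delta_{x/|\Gamma|^{1/d}}\qquad\text{and}\qquad\theta\,\mathbf 1_{z+W_*}\,dx .$$

**Theorem 1.** *Let $\alpha>1+1/d$. The following hold throughout the supercritical phase.*

*(a) As $k\to\infty$,*
$$\mathbb P(k\le|\mathcal C(0)|<\infty)=\exp\big(-(\kappa+o(1))k^\zeta\big).$$

*(b) Put $\xi_0=0$ and $\xi_j=\alpha-1+j/d$ for $1\le j\le d$. If $k\to\infty$ and $n/k\to\infty$, then*
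$$-\log\mathbb P\big(|\mathcal C_n(0)|\ge k,\ 0\notin\mathcal C_n^{(1)}\big)=\min_{0\le j\le d}\big\{\kappa_jk^\zeta+\xi_j\log n\big\}+o(k^\zeta).$$

*(c) For every $\varepsilon>0$ there is $\delta>0$ such that, for large $n$,*
$$\mathbb P\left(\left|\frac{|\mathcal C_n^{(2)}|}{(\kappa^{-1}\log n)^{d/(d-1)}}-1\right|>\varepsilon\right)\le n^{-\delta}.$$

*(d) For every $\varepsilon>0$ there is $c>0$ such that, for large $k$,*
$$\mathbb P\big(\Delta(\mathcal C(0))\ge\varepsilon\ \big|\ k\le|\mathcal C(0)|<\infty\big)\le e^{-ck^\zeta}.$$

Parts (a)–(c) remove the density assumption of [JKM1] and replace both of its order estimates by exact asymptotics. Its remaining assertion, on $\mathcal C_n^{(1)}$, is contained in Lemma 3.

In (b), the term with $j\ge1$ corresponds to a single long edge from the origin to a droplet on a face of codimension $j$. The rate is $\kappa/2$ when $\log n\ll k^\zeta$, and $\kappa$ when $\log n\gg k^\zeta$.

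The method also gives the rate for all other values of $\alpha$. Put
$$a_k=\begin{cases}k^\zeta,&\alpha>1+1/d,\\ k^\zeta\log k,&\alpha=1+1/d,\\ k^{2-\alpha},&1<\alpha<1+1/d.\end{cases}$$

**Theorem 2.** *Let $1<\alpha\le1+1/d$. Throughout the supercritical phase,*
$$-\log\mathbb P(k\le|\mathcal C(0)|<\infty)\sim\theta^\alpha\sigma\,a_k,$$
*where*
$$\sigma=p\beta^{d\alpha}\cdot\begin{cases}\displaystyle\int_B\int_{B^c}\|x-y\|^{-d\alpha}\,dy\,dx,&\alpha<1+1/d,\\[2mm] v_{d-1}v_d^{1/d},&\alpha=1+1/d.\end{cases}$$
*Here $B$ is a ball of volume one, and $v_i$ is the volume of the unit ball in $\mathbb R^i$.*

### 1.4 Method

A long-range cluster can split into distant pieces at only polynomial cost. It therefore cannot be confined to a window of polynomial size, and its possible coarse shapes cannot be enumerated. Section 3 replaces enumeration by an exploration inequality. This reduces the upper bound to an estimate for one deterministic set, for every $\alpha>1$.

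Sections 4 and 5 then follow the $L^1$ approach to the Wulff construction of Cerf [Cer] and Bodineau [Bod], adapted to infinite range. The ideas of covering the reduced boundary, slicing to repair an approximate interface, and approximating by polytopes come from that approach. The coarse graining is in the spirit of Pisztora [Pis], and the splitting into distant pieces is Lions's concentration-compactness. The mechanism behind Theorem 2, the absence of long edges between local giants, is that of [JKM2, JKM3].

Constants $c,C>0$ may change from line to line.

## 2. Giants in boxes

Put $J=-\log(1-q)$, so that $q\le J\le Cq$. The *weight* of an edge set $\mathcal F$ is $J(\mathcal F)=\sum_{\{x,y\}\in\mathcal F}J(x-y)$. All edges of $\mathcal F$ are closed with probability $e^{-J(\mathcal F)}$. We write $J(A,A')$ for the weight of the edges between disjoint sets $A$ and $A'$.

A **box** is a product of finite integer intervals whose longest side is at most four times its shortest. The **giant** $G_Q$ of a box $Q$ is the largest cluster of the graph induced on $Q$, with ties broken lexicographically.

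We use Harris's inequality, Freedman's martingale inequality and three results from the literature.

* **(LG)** For every $\varepsilon>0$, $\mathbb P(|G_Q|\ge(\theta-\varepsilon)|Q|)\to1$ for $Q=[-\ell,\ell]^d$ as $\ell\to\infty$. This is [Bäu, Theorem 1.8 and Remark 1.5], which uses [Ber] for $\alpha<2$. Its hypothesis is that the probabilities $1-e^{-tJ}$ percolate for some $t<1$. This holds because $1-e^{-tJ}\ge tq$.
* **(LSS)** A site process with a fixed finite range of dependence, and marginals close enough to $1$, dominates Bernoulli site percolation with any prescribed parameter below $1$ [LSS].
* **(DP)** Let $\eta>0$. In Bernoulli site percolation with parameter close enough to $1$, a cube of large side $\ell$ contains a cluster of density at least $1-\eta$ with probability at least $1-e^{-c\ell^{d-1}}$ [DP, Theorem 1.1].

**Lemma 3.** *For every $\varepsilon\in(0,\theta)$ there are $m$ and $c>0$ such that each sufficiently large box $Q$ has the following two properties with probability at least $1-e^{-c|Q|^\zeta}$:*

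* *$\big||G_Q|-\theta|Q|\big|\le\varepsilon|Q|$;*
* *at most $\varepsilon|Q|$ vertices $x\in Q\setminus G_Q$ have $|\mathcal C_Q(x)|>m$.*

We call a box with these properties **$\varepsilon$-typical**.

*Proof.* Given $\eta>0$, choose $m$ with $\mathbb P(|\mathcal C(0)|>m)\le\theta+\eta/2$. Let $X_Q$ count the vertices $x\in Q$ with $|\mathcal C_Q(x)|>m$. Changing one edge changes $X_Q$ by at most $2m$. The edge-exposure martingale therefore has increments at most $2m$ and total conditional variance at most $4m^2|Q|\sum_zq(z)$. By Freedman's inequality,
$$\mathbb P\big(X_Q>(\theta+\eta)|Q|\big)\le e^{-c|Q|}.\tag{2}$$
By (2) with $\eta=\varepsilon/2$, it remains to show that $|G_Q|\ge(\theta-\varepsilon/2)|Q|$ with the required probability.

Tile $\mathbb Z^d$ by cubes $Q_z$, $z\in\mathbb Z^d$, of large odd side $\ell_0$. Call $z$ good if the giants of the $3^d$ cubes $Q_{z'}$ with $\|z'-z\|_\infty\le1$ have density at least $\theta-\varepsilon/4$ and are connected to each other within the union of these cubes. By (LG), and (2) with arbitrarily small $\eta$, the second-largest cluster of this union has size $o(\ell_0^d)$ in probability. Hence $\mathbb P(z\text{ is good})\to1$ as $\ell_0\to\infty$, and (LSS) applies.

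The sites $z$ whose $3^d$ cubes lie in $Q$ form a rectangle of bounded aspect ratio. Cover it by a chain of boundedly many equal cubes contained in it, with consecutive cubes sharing at least a third of their volume. Apply (DP), with small $\eta$, in each cube. The resulting clusters overlap. So, with probability at least $1-e^{-c|Q|^\zeta}$, one connected set of good sites has cubes $Q_z$ covering a fraction at least $1-\varepsilon/4$ of $Q$. Their giants are connected within $Q$. ∎

For $0\le j\le d$, let $\Pi_j=[0,\infty)^j\times\mathbb R^{d-j}$.

**Lemma 4.**

*(a) For every $C_0$ there is $c>0$ such that $\mathbb P(G_Q\not\subset G_{Q'})\le e^{-c|Q|^\zeta}$ for all large boxes $Q\subset Q'$ with $|Q'|\le C_0|Q|$.*

*(b) There is $c_0>0$ such that $\mathbb P(x\in G_Q)\ge c_0$ for all large boxes $Q$ and all $x\in Q$.*

*(c) Let $X$ be a compact convex neighbourhood of $0$, invariant under sign changes of coordinates, and let $\varepsilon>0$. As $L\to\infty$, with probability $1-o(1)$ the graph induced on $LX\cap\Pi_j$ has a cluster of size at least $(\theta-\varepsilon)L^d|X\cap\Pi_j|$. With probability at least $c_0-o(1)$, such a cluster contains $0$.*

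*Proof.* (a) If both boxes are $\varepsilon$-typical and $\varepsilon$ is small, no cluster of $Q'$ other than $G_{Q'}$ is large enough to contain $G_Q$.

(b) Take nested cubes $x\in Q_0\subset Q_1\subset\dots\subset Q_i\subset Q$ with sides $\ell_0,2\ell_0,\dots,2^i\ell_0$ and $|Q|\le8^d|Q_i|$. If $\ell_0$ is a large constant, then by (a) and Lemma 3, with probability at least $1/2$ the cube $Q_0$ meets a cluster of $Q$ of size at least $\theta|Q|/2$. This event is increasing. By Harris's inequality, we may also require all nearest-neighbour edges of $Q_0$ to be open, at constant cost. Thus $\mathbb P(|\mathcal C_Q(x)|\ge\theta|Q|/2)$ is bounded below. By Lemma 3, the probability that a cluster other than $G_Q$ is this large tends to $0$.

(c) Consider the cubes $\lfloor\eta L\rfloor(z+[0,1)^d)$, $z\in\mathbb Z^d$, contained in $LX\cap\Pi_j$. Their number is bounded in $L$. For small $\eta$ they fill all but an arbitrarily small fraction of this set. By convexity and symmetry, each is joined to the cube $z=0$ through face-adjacent cubes of the family: move one coordinate of $z$ at a time towards $0$. Now apply Lemma 3 to each cube, (a) to unions of adjacent cubes, and (b) to the cube $z=0$. ∎

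## 3. Reduction to a deterministic set

In this section $\alpha>1$ is arbitrary and $k$ is large. The set $\Lambda$ is either $\mathbb Z^d$ or a lattice cube with $|\Lambda|>2k/\theta$. Let $O\subset\Lambda$ consist of one or two vertices, and put
$$\mathcal C=\bigcup_{x\in O}\mathcal C_\Lambda(x).$$
All estimates are uniform in $\Lambda$ and $O$.

### 3.1 Exploration

Given a partition of $\Lambda$ into finite parts, explore $\mathcal C$ as follows. Suppose that parts $D_1,\dots,D_i$ have been visited, and that exactly the edges of $\Lambda$ with an endpoint in them have been revealed. Look for a vertex outside these parts that belongs to $O$ or is joined to $O$ by revealed open edges. If there is none, stop and set $T=i$. Otherwise let $x_{i+1}$ be the first such vertex in a fixed enumeration, and visit its part $D_{i+1}$.

If $\mathcal C$ is finite, the visited parts are exactly those that meet $\mathcal C$, so $T\le|\mathcal C|$. Given the first $i$ steps, the edges inside $D_{i+1}$ have their unconditioned law.

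**Lemma 5.** *For each part $D$, let $Y_D\ge0$ depend only on the edges inside $D$, and suppose that $\mathbb EY_D\le1/k$. Then*
$$\mathbb E\Big[\mathbf 1_{\{|\mathcal C|\le k\}}\prod_{D:\,D\cap\mathcal C\ne\emptyset}(1+Y_D)\Big]\le e .$$

*Proof.* Successive conditioning gives $\mathbb E\prod_{i\le T\wedge k}(1+Y_{D_i})\le(1+1/k)^k$. ∎

### 3.2 Coarse graining

Put $r=\lceil(\log k)^2\rceil$. Partition $\Lambda$ into a product grid of **blocks** with sides in $[r,2r]$. If $\Lambda=\mathbb Z^d$, take all sides equal to $r$. For a union $S$ of blocks, let $b(S)$ be the number of face-adjacent pairs of blocks with exactly one member in $S$.

Fix $\gamma\in(0,\theta)$, and call a block $Q$ **rich** if $|G_Q|\ge\gamma|Q|$. Define the random set
$$\mathbf S=\bigcup\{Q:\ Q\text{ is rich and }G_Q\subset\mathcal C\}.$$

**Proposition 6.** *For every $M_0$ there are $M$ and a sequence $\delta_k\to0$ such that, for large $k$, the following statements hold on $\{|\mathcal C|=k\}$ outside an event of probability at most $e^{-M_0a_k}$:*

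*(i) $b(\mathbf S)\le Ma_k/r^{d-1}$;*

*(ii) $\sum_Q\big||\mathcal C\cap Q|-\theta|\mathbf S\cap Q|\big|\le\delta_kk$, where the sum is over blocks;*

*(iii) some set $U$ sealed in $\Lambda$ satisfies $|U\triangle\mathbf S|\le\delta_kk$.*

*Proof.* (i) Call an adjacent pair $Q,Q'$ broken if one of the two blocks is not rich, or if their giants are not connected within $Q\cup Q'$. By Lemmas 3 and 4(a), this has probability at most $e^{-cr^{d-1}}$, with $c=c(\gamma)$. Every pair counted by $b(\mathbf S)$ is broken and meets $\mathcal C$.

The adjacent pairs split into $2d$ classes, each consisting of disjoint pairs. Apply Lemma 5 to the partition formed by the pairs of one class and the leftover blocks. Take $Y=k^{-1}e^{cr^{d-1}}\mathbf 1_{\rm broken}$ on pairs and $Y=0$ on leftover blocks. Markov's inequality gives
$$\mathbb P(|\mathcal C|=k,\ b(\mathbf S)>t)\le2de\,\big(ke^{-cr^{d-1}}\big)^{t/(2d)} .$$
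Since $r^{d-1}\gg\log k$, this is at most $\frac12e^{-M_0a_k}$ for $t=Ma_k/r^{d-1}$ with $M$ large.

(ii), (iii) Fix $\varepsilon\in(0,\theta-\gamma)$, and take $m$ from Lemma 3. Explore $\mathcal C$ using the partition into blocks. Put $T_0=\lceil4k/(c_0\gamma r^d)\rceil$, and note that $T_0/a_k\to\infty$. We discard three events, each of probability at most $e^{-cT_0}$ for large $k$.

1. *$|\mathcal C|=k$ and $T>T_0$.* At each step, with conditional probability at least $c_0/2$, the new block is rich and its giant contains the entry vertex $x_i$. This follows from Lemmas 3 and 4(b). Each such success contributes at least $\gamma r^d$ vertices to $\mathcal C$. On the event in question there are therefore at most $c_0T_0/4$ successes in the first $T_0$ steps, and a binomial tail bound applies.

2. *More than $\varepsilon T_0$ of the first $T\wedge T_0$ blocks are not $\varepsilon$-typical.* Each new block is atypical with conditional probability $o(1)$. So this event has probability at most $2^{T_0}o(1)^{\varepsilon T_0}$.

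3. *$X>\varepsilon k/m$, where $X$ counts the open edges joining one of the first $T\wedge T_0$ blocks to a different block.* Summability of $J$ gives $\mu:=\max_QJ(Q,\mathbb Z^d\setminus Q)=o(r^d)$. Counting each edge when it is first revealed, we get $\mathbb Ee^X\le e^{2\mu T_0}=e^{o(k)}$. Markov's inequality applies.

Suppose that $|\mathcal C|=k$ and that none of these events occurs. Call a vertex $x$ of a visited block $Q$ *stray* in any of the following cases:

* $Q$ is atypical;
* $Q$ meets $O$;
* $x\notin G_Q$ and $\mathcal C_\Lambda(x)\not\subset Q$.

In the last case, either $|\mathcal C_Q(x)|>m$, or $\mathcal C_Q(x)$ has at most $m$ vertices and contains an endpoint of an edge counted by $X$. So the number of stray vertices is at most
$$(2\varepsilon T_0+2)(2r)^d+2mX\le C\varepsilon k,$$
with $C$ independent of $\varepsilon$.

A non-stray vertex of $\mathcal C$ lies in the giant of a typical block. That block is rich, so it belongs to $\mathbf S$. Conversely, the giant of a typical block of $\mathbf S$ lies in $\mathcal C$ and has density within $\varepsilon$ of $\theta$. Hence the sum in (ii) is at most $C\varepsilon k$.

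Let $U$ be the union of $\mathcal C$ and all clusters of $\Lambda$ contained in $\mathbf S$. It is sealed, and every vertex of $U\triangle\mathbf S$ is stray. Letting $\varepsilon\to0$ sufficiently slowly with $k$ proves (ii) and (iii). ∎

### 3.3 A substitute for the union bound

Number the layers of blocks consecutively in each coordinate direction. For $u\in\{0,\dots,k^3-1\}$, cut $\Lambda$ in every direction just before each layer whose number is congruent to $u$ modulo $k^3$. This gives a partition $\mathcal D_u$ of $\Lambda$ into **cells**. Each cell is a rectangular array of at most $k^{3d}$ blocks.

A set $S$ is **$u$-deep** if, for each $x\in S$, all vertices of $\Lambda$ within distance $k$ of $x$ lie in the cell of $x$. Each block of $S$ rules out at most $2dk$ values of $u$. Thus, on $\{|\mathcal C|=k\}$, the set $\mathbf S$ is $u$-deep for some $u$.

Call $(u,S)$ **admissible** if $S$ is a $u$-deep union of blocks with
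$$b(S)\le Ma_k/r^{d-1},\qquad\big|\theta|S|-k\big|\le\delta_kk .$$
When $|\mathcal C|=k$ and (i) and (ii) hold, some pair $(u,\mathbf S)$ is admissible.

Suppose that for each cell $D$ and each union of blocks $S'\subset D$ we are given an event $\mathcal E(D,S')$ depending only on the edges inside $D$. Put
$$\mathcal E_u(S)=\bigcap_{D\in\mathcal D_u:\ D\cap S\ne\emptyset}\mathcal E(D,S\cap D).$$

**Proposition 7.** *For any family $\mathcal S$ of admissible pairs,*
$$\mathbb P\big(|\mathcal C|=k,\ \exists u:\ (u,\mathbf S)\in\mathcal S\text{ and }\mathcal E_u(\mathbf S)\text{ occurs}\big)\le e^{o(a_k)}\sup_{(u,S)\in\mathcal S}\mathbb P(\mathcal E_u(S)).$$

*Proof.* Denote the supremum by $\pi$, and fix $u$. For a union of blocks $\emptyset\ne S'\subsetneq D$, let $b_D(S')\ge1$ count the adjacent pairs inside $D$ that $S'$ separates. These pairs determine $S'$ up to complementation in $D$. So at most $2(dk^{3d})^b$ sets have $b_D(S')=b$. Define
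$$Y_D=\sum_{\emptyset\ne S'\subsetneq D}k^{-(3d+2)b_D(S')}\,\frac{\mathbf 1_{\mathcal E(D,S')}}{\mathbb P(\mathcal E(D,S'))},$$
omitting null events. Then $\mathbb EY_D\le2\sum_{b\ge1}(d/k^2)^b\le1/k$.

An admissible $S$ contains no entire cell. Indeed, by deepness such a cell would be all of $\Lambda$, whereas $|S|<|\Lambda|$. Also, distinct cells are independent, and each cell meeting $\mathbf S$ meets $\mathcal C$. So on the event in question, for this $u$, almost surely
$$\prod_{D\cap\mathcal C\ne\emptyset}(1+Y_D)\ge k^{-(3d+2)Ma_k/r^{d-1}}\,\pi^{-1}=e^{-o(a_k)}\pi^{-1}.$$
Apply Lemma 5 and Markov's inequality, and sum over the $k^3$ values of $u$. ∎

## 4. The upper bound for $\alpha>1+1/d$

In Sections 4–6 we assume that $\alpha>1+1/d$, so that $\sum_z\|z\|J(z)<\infty$.

If $X\subset\mathbb R^d$ is convex with diameter at most $\ell$, where $\ell\ge1$, then
$$\big|\{x\in X\cap\mathbb Z^d:x+z\notin X\}\big|\le C\|z\|\ell^{d-1}\qquad(z\in\mathbb Z^d).\tag{3}$$
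For unit vectors $z$ this follows by counting lattice lines. The general case follows from the triangle inequality for symmetric differences.

**Lemma 8.** *We have $c\le\tau\le C$, and $\tau$ is invariant under sign changes of coordinates.*

*Proof.* The symmetry is immediate from (1). For the upper bound, close all edges leaving $\ell K\cap H_\nu$. By (3), their weight is at most $C\ell^{d-1}$.

For the lower bound, note that $\ell K$ contains $Q=[-t,t]^d$, where $t=\lfloor\ell/(2\sqrt d)\rfloor$. The cube $Q$ has two opposite corner cubes of side $t$, with $Q^-\subset H_\nu$ and $Q^+\cap H_\nu=\emptyset$. With probability at least $1-e^{-c\ell^{d-1}}$, their giants both lie in $G_Q$ and both have at least $\theta t^d/2$ vertices. A sealed set then contains both giants or is disjoint from both. So the event in (1) fails when $\delta$ is small. ∎

Thus $W$ is a compact convex neighbourhood of $0$, invariant under sign changes. Its support function $h(\nu)=\max_{x\in W}x\cdot\nu$ satisfies $0<h\le\tau$.

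We use the relative isoperimetric inequality in a cube, and local $L^1$ compactness of sets of bounded perimeter [Mag, Ch. 12]. We also use the following three facts. Here $E$ has finite volume and perimeter, $\partial^*E$ is its reduced boundary, and $\nu_E$ is its outer normal.

* **Blow-up** [Mag, Ch. 15]. Let $x\in\partial^*E$ and $\nu=\nu_E(x)$, and let $K$ be a cube as in (1). As $\rho\to0$,
$$\big|(E\triangle(x+H_\nu))\cap(x+\rho K)\big|=o(\rho^d),\qquad\int_{\partial^*E\cap(x+\rho K)}h(\nu_E)\,d\mathcal H^{d-1}\sim h(\nu)\rho^{d-1}.$$
* **Vitali's theorem** [Fal, Theorem 1.10]. Suppose that each point of a Borel set lies in arbitrarily small members of a family of closed sets. Then some countable disjoint subfamily either satisfies $\sum\mathrm{diam}^{d-1}=\infty$ or covers $\mathcal H^{d-1}$-almost all of the set.
* **Wulff's inequality** [Mag, Ch. 20; FM]. We have $\int_{\partial^*E}h(\nu_E)\,d\mathcal H^{d-1}\ge d|W|^{1/d}|E|^\zeta$. If $|E|>0$, equality holds only for translated dilates of $W$, up to null sets.

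The **$k$-rank** of $x\in\Lambda$ is the number of coordinate directions in which $x$ is within distance $k$ of a face of $\Lambda$. In $\mathbb Z^d$ it is $0$. Let $\mathrm{rk}_k(\Gamma)$ be the largest $k$-rank of a vertex of $\Gamma$.

**Proposition 9.** *For every $\varepsilon>0$ there is $k_0$ such that, whenever $k\ge k_0$, $|\Lambda|\ge k_0k$, $|O|\le2$ and $0\le j\le d$,*
$$\mathbb P\big(|\mathcal C|=k,\ \mathrm{rk}_k(\mathcal C)\le j\big)\le e^{-(1-\varepsilon)\kappa_jk^\zeta}.\tag{4}$$
*Moreover, in $\mathbb Z^d$,*
$$\limsup_{k\to\infty}k^{-\zeta}\log\mathbb P\big(|\mathcal C(0)|=k,\ \Delta(\mathcal C(0))\ge\varepsilon\big)<-\kappa.\tag{5}$$

*Proof.* It suffices to work along sequences with $k\to\infty$, $|\Lambda|/k\to\infty$ and $j$ fixed. Put $L=k^{1/d}$. For $S\subset\mathbb Z^d$, write $\hat S=L^{-1}(S+[-\frac12,\frac12)^d)$.

Apply Propositions 6 and 7 with $\gamma=\theta/2$, $M_0=\kappa+1$ and
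$$\mathcal E(D,S')=\mathrm{Sep}(D,S',\delta_kk).$$
Property (iii) implies $\mathcal E_u(\mathbf S)$, because $U\cap D$ is sealed in $D$.

For (4), let $\mathcal S$ consist of the admissible pairs in which every block of $S$ contains a vertex of $k$-rank at most $j$. For (5), take $j=0$ and require also that
$$\inf_z|\hat S\triangle(z+W_*)|\ge\varepsilon/2.\tag{6}$$
This is allowed because, by (ii), the rescaled empirical measure of $\mathcal C$ is within $o(1)$ of $\theta\mathbf 1_{\hat{\mathbf S}}\,dx$.

It remains to bound $\mathbb P(\mathcal E_u(S))$ along an arbitrary deterministic sequence of pairs $(u,S)\in\mathcal S$. We may pass to subsequences.

*Step 1: the sets $\hat S$ have bounded perimeter.* At most $(2r)^{d-1}b(S)\le CL^{d-1}$ nearest-neighbour edges join $S$ to $\Lambda\setminus S$. Suppose that $\Lambda$ is finite, with side $N$. An axis-parallel lattice line in $\Lambda$ with an end in $S$ either contains one of these edges or lies entirely in $S$. There are at most $d|S|/N=o(L^{d-1})$ lines of the second kind. So the perimeter of $\hat S$ in $\mathbb R^d$ is bounded. Also, $|\hat S|\to1/\theta$.

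*Step 2: decomposition into distant pieces.* Order the unit grid cubes so that the volumes $w_1\ge w_2\ge\cdots$ of $\hat S$ in them decrease. Then $w_l\le C/l$. For large $l_0$, the relative isoperimetric inequality gives
$$\sum_{l>l_0}w_l\le(C/l_0)^{1/d}\sum_{l>l_0}w_l^\zeta\le Cl_0^{-1/d},\tag{7}$$
uniformly in $k$.

Pass to a subsequence along which, for all $l$ and $l'$, the displacement between the $l$th and $l'$th cubes is eventually constant or tends to infinity. Bounded displacement is an equivalence relation on the indices. Choose one cube from each class, and call its position $z_i=z_i(k)$. Along a further subsequence, $\hat S-z_i$ converges locally in $L^1$ to a set $E_i$ of finite perimeter. The points $z_i$ diverge from each other, so (7) yields
$$\sum_i|E_i|=1/\theta.$$
Discard the indices with $|E_i|=0$.

We may also assume that each face of $\hat\Lambda-z_i$ converges or escapes to infinity. Two opposite faces cannot both converge, since $N/L\to\infty$. At most $j$ faces converge, since there is a vertex of $k$-rank at most $j$ within distance $O(L)=o(k)$ of $Lz_i$. So the limiting open domain $\Omega_i$ is a product of lines and at most $j$ half-lines. It contains $E_i$ up to a null set. Put
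$$I_i=\int_{\partial^*E_i\cap\Omega_i}h(\nu_{E_i})\,d\mathcal H^{d-1}.$$
Reflect $E_i$ successively in the walls of $\Omega_i$. Each reflection doubles the volume and this integral, and creates no perimeter on the wall. Wulff's inequality gives $I_i\ge2^{-j/d}d|W|^{1/d}|E_i|^\zeta$. By concavity,
$$\sum_iI_i\ge\kappa_j.\tag{8}$$

In the setting of (5), this inequality is strict. Equality would force a single piece, equal to a translate of $W_*$. Since the volumes converge, $\hat S-z_i$ would converge to it in $L^1(\mathbb R^d)$, contradicting (6).

*Step 3: the probability cost is at least $\sum_iI_i$.* Fix a small $\eta>0$. For each $\nu$, fix a cube $K_\nu$ as in (1). Since $h\le\tau$, there is $\delta_\nu\in(0,1/4)$ such that
$$\mathbb P\big(\mathrm{Sep}(\ell K_\nu,H_\nu,2\delta_\nu\ell^d)\big)\le e^{-(1-\eta)h(\nu)\ell^{d-1}}\quad\text{for all large }\ell.\tag{9}$$

Consider the cubes $K=x+\rho K_\nu\subset\Omega_i$, with $x\in\partial^*E_i$ and $\nu=\nu_{E_i}(x)$, that satisfy
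$$|(E_i\triangle(x+H_\nu))\cap K|<\delta_\nu\rho^d,\qquad\frac12\le\frac{\int_{\partial^*E_i\cap K}h(\nu_{E_i})\,d\mathcal H^{d-1}}{h(\nu)\rho^{d-1}}\le1+\eta.$$
By blow-up, each point of $\partial^*E_i\cap\Omega_i$ is the centre of arbitrarily small such cubes. The lower bound $1/2$ excludes the first alternative in Vitali's theorem. So there is a finite disjoint family of these cubes with
$$\sum h(\nu)\rho^{d-1}\ge(1-2\eta)I_i.$$

Choose such families for finitely many $i$. Replace each cube $K$ by $L(z_i+K)$, and move its centre to a nearest lattice point. For large $k$, the resulting cubes are disjoint and their lattice points lie in $\Lambda$. Each meets $S$ and has diameter $O(L)$, so by deepness it lies in a single cell that meets $S$.

In each cube, $S$ differs from the corresponding half-cube in at most $\delta_\nu(\rho L)^d+o(k)$ lattice points. Since $\delta_k\to0$, the event $\mathcal E_u(S)$ implies in each cube a translate of the event in (9), with $\ell=\rho L$. These events are independent. Multiply their probabilities, let $\eta\to0$, and include more and more indices $i$. This gives
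$$\liminf_{k\to\infty}-k^{-\zeta}\log\mathbb P(\mathcal E_u(S))\ge\sum_iI_i.$$
Together with (8) and its strict version, this proves (4) and (5). ∎

## 5. The lower bound for $\alpha>1+1/d$

**Proposition 10.** *For every $\varepsilon_0>0$ there is $A_0$ such that, for $0\le j\le d$ and large $k$,*
$$\mathbb P\Big(|\mathcal C_{\Pi_j}(0)|\ge k,\ \ \mathcal C_{\Pi_j}(0)\subset[-A_0k^{1/d},A_0k^{1/d}]^d\Big)\ge e^{-(\kappa_j+\varepsilon_0)k^\zeta}.$$

*Proof.* The set $W$ is the intersection of countably many of its defining half-spaces. So there is a finite set $\mathcal N$ of directions, invariant under sign changes, such that
$$P=\{x:x\cdot\nu\le\tau(\nu)\text{ for all }\nu\in\mathcal N\}$$
is a polytope with $d|P|^{1/d}\theta^{-\zeta}\le\kappa+\varepsilon_0/2$.

Put $P_j=P\cap\Pi_j$, so that $|P_j|=2^{-j}|P|$. Let $F_\nu\subset\{x\cdot\nu=\tau(\nu)\}$ denote the facets of $P_j$ that do not lie in $\partial\Pi_j$. Decomposing $P_j$ into cones with apex $0$ gives
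$$\sum_\nu\tau(\nu)\mathcal H^{d-1}(F_\nu)=d|P_j|.\tag{10}$$

Below, $C$ depends only on the model and on $P$. Choose parameters in the following order:

1. a small $\varepsilon>0$;
2. $R\ge d$ with $\sum_{\|z\|>R}\|z\|J(z)\le\varepsilon$, and then $\eta=\varepsilon/R$;
3. $\delta>0$, small in terms of $\varepsilon$ and $R$;
4. for each $\nu\in\mathcal N$, a cube $K_\nu$ as in (1) and a sufficiently large $\ell=\ell_\nu$ with
$$\mathbb P\big(\mathrm{Sep}(\ell K_\nu,H_\nu,\delta\ell^d)\big)\ge e^{-(\tau(\nu)+\varepsilon)\ell^{d-1}}.$$

Arbitrarily large such $\ell$ exist, because the limit in $\delta$ in (1) is increasing. Finally let $L\to\infty$, and put $A=LP_j\cap\mathbb Z^d$.

*Step 1: cubes along the facets.* Tile the hyperplane of $LF_\nu$ by $(d-1)$-dimensional cubes of side $\ell_\nu+2d$, aligned with $K_\nu$. Keep the tiles whose centres lie in $LF_\nu$ at distance at least $\sqrt L$ from its relative boundary. At a lattice point nearest to each kept centre, place a translate of $\ell_\nu K_\nu$.

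For large $L$, the resulting cubes $K_i$ are disjoint and lie in $\Pi_j$. Inside $K_i$, the set $A$ differs from the corresponding half-cube in at most $C\ell^{d-1}\le\delta\ell^d$ points. Here and below, $\nu$ and $\ell$ are those of $K_i$. Hence
$$\mathbb P\big(\mathrm{Sep}(K_i,A,2\delta\ell^d)\big)\ge e^{-(\tau(\nu)+\varepsilon)\ell^{d-1}}.\tag{11}$$

*Step 2: slicing.* For $0\le t\le t_*:=\lfloor\eta\ell/R\rfloor$, let $K_i^t$ be the cube of side $\ell-2tR$ concentric with $K_i$. The shells $K_i^{t-1}\setminus K_i^t$ are disjoint, and each has at most $CR\ell^{d-1}$ lattice points.

If $U$ witnesses the event in (11), then some shell meets $U\triangle A$ in a set $Z$ with $|Z|\le3\delta R\ell^{d-1}/\eta$. For small $\delta$ and large $\ell$, this bound is at most $\varepsilon\ell^{d-1}$, and the number of possible pairs $(t,Z)$ is at most $e^{\varepsilon\ell^{d-1}}$.

By the pigeonhole principle, we can fix a deterministic cube $K_i'=K_i^{t-1}$ and a deterministic set $Z_i\subset K_i'$ with $|Z_i|\le\varepsilon\ell^{d-1}$ such that the following decreasing event has probability at least $e^{-(\tau(\nu)+2\varepsilon)\ell^{d-1}}$:

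> $\mathcal A_i$: there is a set $U_i$ sealed in $K_i'$ such that every point of $U_i\triangle(A\cap K_i')$ within distance $R$ of a lattice point outside $K_i'$ belongs to $Z_i$.

*Step 3: closing the remaining edges.* Let $\mathcal F$ consist of the following edges of $\Pi_j$:

* edges with an endpoint in some $Z_i$;
* edges longer than $R$ with exactly one endpoint in $A$, or exactly one endpoint in some $K_i'$;
* edges of length at most $R$ that have exactly one endpoint in $A$ and are not contained in any $K_i'$.

The first class has weight at most $C\varepsilon L^{d-1}$. So does the second, by (3) and the choice of $R$.

The segment of an edge in the third class meets $\bigcup_\nu LF_\nu$. The meeting point lies in no $K_i^{t_*}$, since otherwise both endpoints would lie in $K_i'$. In each kept tile, the part not covered by $K_i^{t_*}$ lies within distance $\eta\ell+C$ of the tile's boundary. At most $CR\eta\ell^{d-1}$ lattice points are within distance $R$ of that part. The parts of the facets outside the kept tiles contribute $o(L^{d-1})$ further points. Since $R\eta=\varepsilon$, we obtain
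$$J(\mathcal F)\le C\varepsilon L^{d-1}.$$

Let $\mathcal A$ be the event that all the $\mathcal A_i$ occur and all edges of $\mathcal F$ are closed. By Harris's inequality and (10),
$$\mathbb P(\mathcal A)\ge\exp\big(-(d|P_j|+C\varepsilon)L^{d-1}\big).\tag{12}$$

On $\mathcal A$, the set $U=(A\setminus\bigcup_iK_i')\cup\bigcup_iU_i$ is sealed in $\Pi_j$. To see this, take an edge with exactly one endpoint in $U$. If it lies inside one $K_i'$, it is closed because $U_i$ is sealed. Suppose that it lies inside none. If it has an endpoint in $U\triangle A$, that endpoint is in some $K_i'$ and the other is not. The edge is then longer than $R$ or meets $Z_i$, so it belongs to $\mathcal F$. If it has no endpoint in $U\triangle A$, it has exactly one endpoint in $A$, and again it belongs to $\mathcal F$.

Since $0\in U\subset2LP$, the event $\mathcal A$ implies $\mathcal C_{\Pi_j}(0)\subset2LP$.

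*Step 4: filling the droplet.* For large $L$, the event $\mathcal A$ does not depend on the edges inside $(1-\varepsilon)LP_j$. By Lemma 4(c), with probability at least $c_0/2$ these edges connect $0$ to at least $(1-C\varepsilon)\theta|P_j|L^d$ vertices. Choose $L$ so that this number equals $k$. Then
$$\frac{(d|P_j|+C\varepsilon)L^{d-1}}{k^\zeta}\ \longrightarrow\ d|P_j|^{1/d}\theta^{-\zeta}\le\kappa_j+\varepsilon_0/2\qquad(\varepsilon\to0).$$
So (12), with $\varepsilon$ small, proves the proposition. ∎

## 6. Proof of Theorem 1

We use repeatedly that $\sum_{m\ge k}m^Ce^{-tm^\zeta}=e^{-(t+o(1))k^\zeta}$ for fixed $t>0$. By Lemma 3, for every fixed $k_0$ and large $n$,
$$\mathbb P\big(|\mathcal C_n^{(2)}|>n/k_0\big)\le e^{-cn^\zeta}.\tag{13}$$
With $\varepsilon_0$ and $A_0$ as in Proposition 10, put $B_x=x+[-A_0k^{1/d},A_0k^{1/d}]^d$.

### Parts (a) and (d)

For (a), sum (4) over cluster sizes, with $\Lambda=\mathbb Z^d$ and $j=0$. Proposition 10 with $j=0$ gives the matching lower bound. For (d), sum the bound from (5) over cluster sizes and divide by the probability in (a).

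### Part (b), upper bound

Fix $\varepsilon>0$, and take $k_0$ from Proposition 9. Since $n/k\to\infty$, the probability in (13) is negligible compared with $e^{-\kappa k^\zeta}$. It therefore suffices to prove that, for $k\le m\le n/k_0$,
$$\mathbb P\big(|\mathcal C_n(0)|=m,\ \mathrm{rk}_m(\mathcal C_n(0))=j\big)\le m^Cn^{-\xi_j}e^{-(1-\varepsilon)\kappa_jm^\zeta}.\tag{14}$$
If $j=0$ or $N\le m^3$, this follows directly from (4).

Suppose that $j\ge1$ and $N>m^3$. The cluster contains a vertex $x$ of $m$-rank $j$. There are at most $Cm^dn^{1-j/d}$ such vertices, and each has $\|x\|\ge N/3$.

Call an edge long if its length is at least $N/(3m)$. Every path from $0$ to $x$ in the cluster uses a long edge. Contract the other open edges of the cluster, take a spanning tree of the result, and delete a tree edge on the path from $0$ to $x$. This splits the cluster into two internally connected sets $\Gamma\ni0$ and $\Gamma'\ni x$ such that all open edges between them are long.

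For fixed $\Gamma$ and $\Gamma'$, let $w$ be the weight of the long edges between them. Then
$$w\le Cm^2(m/N)^{d\alpha}\le1.$$
Consider the event that $\mathcal C_n(0)=\Gamma\cup\Gamma'$, both sets are internally connected, and all open edges between them are long. Its probability is exactly
$$(e^w-1)\,\mathbb P\big(\mathcal C_{\Lambda_n}(0)=\Gamma,\ \mathcal C_{\Lambda_n}(x)=\Gamma'\big).$$
Moreover, $e^w-1\le m^Cn^{-\alpha}$. Sum over $\Gamma$ and $\Gamma'$, apply (4) with $O=\{0,x\}$, and then sum over $x$. The resulting power of $n$ is $1-j/d-\alpha=-\xi_j$. This proves (14).

### Part (b), lower bound

Let $Q_*=[N/8,N/4]^d$. Since $n/k\to\infty$, with probability $1-o(1)$ its giant has more than $|B_0\cap\mathbb Z^d|+1$ vertices. This event is independent of the event in Proposition 10 with $j=0$, which depends only on edges meeting $B_0$. Their intersection gives the term $j=0$.

Let $j\ge1$. Consider the vertices $x\in\Lambda_n$ whose first $j$ coordinates are minimal and whose other coordinates lie in $[-N/4,N/4]$. There are at least $cn^{1-j/d}$ of them. For each one,
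$$B_x\cap(x+\Pi_j)\cap\mathbb Z^d\subset\Lambda_n\subset x+\Pi_j.$$
By Proposition 10, with probability at least $e^{-(\kappa_j+\varepsilon_0)k^\zeta}$ the cluster $\mathcal C_{\Lambda_n}(x)$ has at least $k$ vertices and lies in $B_x$. Conditionally on this cluster, with probability bounded below, the origin is isolated and the giant of $Q_*$ is as large as above.

Now open the edge $\{0,x\}$. This multiplies the probability by $q(x)/(1-q(x))\ge cn^{-\alpha}$. In the new configuration, $|\mathcal C_n(0)|\ge k$ and $0\notin\mathcal C_n^{(1)}$. The events obtained for different $x$ are disjoint, because $x$ is the only neighbour of the origin. Summing over $x$ gives the lower bound $cn^{-\xi_j}e^{-(\kappa_j+\varepsilon_0)k^\zeta}$. Since $\varepsilon_0$ is arbitrary, (b) follows.

### Part (c)

We may assume that $\varepsilon<1$. First let $k=\lceil(1+\varepsilon)(\kappa^{-1}\log n)^{1/\zeta}\rceil$. A cluster of size $m$ and $m$-rank $j$ contains one of the at most $Cm^dn^{1-j/d}$ vertices of $m$-rank $j$. Apply (4), with a sufficiently small error parameter, at each such vertex. Sum over $k\le m\le n/k_0$ and use (13). For some $\eta>0$, this gives
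$$\mathbb P(|\mathcal C_n^{(2)}|\ge k)\le e^{-cn^\zeta}+\sum_{j=0}^dn^{1-j/d-(1+\eta)2^{-j/d}}\le Cn^{-\eta/2}.$$
The last step uses $2^{-t}\ge\max(1-t,\frac12)$ for $t\in[0,1]$.

Next let $k=\lceil(1-\varepsilon)(\kappa^{-1}\log n)^{1/\zeta}\rceil$. For each $x\in k\mathbb Z^d$ with $B_x\cap\mathbb Z^d\subset\Lambda_n$, define
$$\mathcal B_x=\{|\mathcal C(x)|\ge k,\ \mathcal C(x)\subset B_x\}.$$
Let $Z$ count the events $\mathcal B_x$ that occur. The sets $B_x$ are disjoint, so $Z\ge2$ implies $|\mathcal C_n^{(2)}|\ge k$. By Proposition 10 with small $\varepsilon_0$, we have $\mathbb EZ\ge n^\eta$ for some $\eta>0$.

For disjoint finite sets $\Gamma\ni x$ and $\Gamma'\ni y$,
$$\mathbb P(\mathcal C(x)=\Gamma,\ \mathcal C(y)=\Gamma')=e^{J(\Gamma,\Gamma')}\,\mathbb P(\mathcal C(x)=\Gamma)\,\mathbb P(\mathcal C(y)=\Gamma').$$
Hence $\mathbb P(\mathcal B_x\cap\mathcal B_y)\le e^{J(B_x,B_y)}\mathbb P(\mathcal B_x)\mathbb P(\mathcal B_y)$. Also,
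$$\sum_{y\ne x}J(B_x,B_y)\le Ck\sum_{\|z\|\ge k/2}J(z)=o(1).$$
It follows that $\operatorname{Var}Z\le2\mathbb EZ$. Chebyshev's inequality gives $\mathbb P(Z<2)\le Cn^{-\eta}$. ∎

**Remark.** The proofs of (a), (c) and (d) do not use the power-law form of $q$. They apply to every kernel $q<1$ with the symmetries of the lattice that is positive on nearest neighbours and satisfies $\sum_z\|z\|q(z)<\infty$, $\theta>0$ and (LG). By [Bäu], this includes supercritical kernels of this kind with $q(z)=O(\|z\|^{-2d})$.

## 7. Proof of Theorem 2

Put $s=d\alpha\in(d,d+1]$ and $\lambda=p\beta^s$. For $\rho\ge1$, define
$$g_\rho(z)=\lambda(\|z\|\vee\rho)^{-s},\qquad\mathcal I_\rho(E)=\int_E\int_{E^c}g_\rho(x-y)\,dy\,dx=\int g_\rho(z)\,|E\setminus(E+z)|\,dz.$$
The kernel $g_\rho$ is integrable, radial and nonincreasing. By the Riesz rearrangement inequality [LL, Theorem 3.7], balls maximise $\iint_{E\times E}g_\rho(x-y)$ at fixed volume. They therefore minimise $\mathcal I_\rho$.

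Let $B_R$ now denote the ball of radius $R$ about $0$. If $R\to\infty$ and $\rho=R^{o(1)}$, then
$$\mathcal I_\rho(B_R)\sim\sigma\,a_{|B_R|}.\tag{15}$$
For $s<d+1$, this follows from scaling and monotone convergence. For $s=d+1$, use $|B_R\setminus(B_R+z)|\sim v_{d-1}R^{d-1}\|z\|$ as $\|z\|/R\to0$. For fixed $\eta>0$, the ranges $\|z\|\le\rho$ and $\|z\|\ge\eta R$ contribute $O(R^{d-1})$. So $\mathcal I_\rho(B_R)\sim\lambda v_{d-1}dv_dR^{d-1}\log R$, which is (15).

For $S\subset\mathbb Z^d$, write $\bar S=S+[-\frac12,\frac12)^d$.

### Upper bound

Use Section 3 with $\Lambda=\mathbb Z^d$, $O=\{0\}$, any $\gamma\in(0,\theta)$, and $M_0>\theta^\alpha\sigma$. Let $\mathcal E(D,S')$ be the event that

* all blocks of $S'$ are rich, and
* no open edge joins the giant of a block of $S'$ to the giant of a rich block of $D\setminus S'$.

By the definition of $\mathbf S$, the event $\mathcal E_u(\mathbf S)$ always occurs.

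Take $\rho=r^{2d/(s-d)}$ and $g=g_\rho$. Then $\rho=k^{o(1)}$ and $r^d\int g\to0$, and $J\ge g$ for large $k$. Since $\rho/r\to\infty$, we also have $g(z+z')=(1+o(1))g(z)$, uniformly in $z$ and in $\|z'\|\le Cr$.

Condition on the edges inside the individual blocks of $S'$, and suppose that these blocks are rich. The requirements for different blocks $Q'\subset D\setminus S'$ are then independent. If $Q'$ is rich, the edges from its giant to the giants of $S'$ have weight at least $(1-o(1))w_{Q'}$, where
$$w_{Q'}=\gamma^2\int_{\bar S'}\int_{\bar Q'}g(x-y)\,dy\,dx\le r^d\int g=o(1).$$
The block $Q'$ is rich with probability $1-o(1)$. So its requirement holds with probability at most
$$1-(1-o(1))\big(1-e^{-(1-o(1))w_{Q'}}\big)\le e^{-(1-o(1))w_{Q'}}.$$

Let $(u,S)$ be admissible, and multiply these bounds over blocks and cells. By deepness, the pairs in different cells contribute at most
$$|S|\int_{\|z\|>k/2}g=O(k^{1+d-s})=o(a_k)$$
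to $\mathcal I_\rho(\bar S)$. By rearrangement and (15), uniformly in $(u,S)$,
$$-\log\mathbb P(\mathcal E_u(S))\ge(1-o(1))\gamma^2\mathcal I_\rho(\bar S)-o(a_k)\ge\big(\gamma^2\theta^{\alpha-2}\sigma-o(1)\big)a_k.$$
Propositions 6 and 7 give the same lower bound for $-\log\mathbb P(|\mathcal C(0)|=k)$. Sum the probabilities over cluster sizes and let $\gamma\uparrow\theta$.

### Lower bound

Fix a small $\varepsilon>0$. Let $A=B_R\cap\mathbb Z^d$, where $|B_R|=k/(\theta-\varepsilon)$. Since $|\bar A\triangle B_R|=O(R^{d-1})$,
$$J(A,A^c)=\sum_zJ(z)\,|B_R\setminus(B_R+z)|+O(R^{d-1}).$$
The volume in the sum is $CR^{d-1}$-Lipschitz in $z$. Moreover, $J(z)\sim\lambda\|z\|^{-s}$ and $R^{d-1}=o(a_k)$. Comparison with the integral in (15) gives
$$J(A,A^c)\sim\sigma(\theta-\varepsilon)^{\alpha-2}a_k.\tag{16}$$

Choose $m$ with $\mathbb P(|\mathcal C(0)|>m)\le\theta+\varepsilon$. Then choose $\rho_0$ with $m\sum_{\|z\|>\rho_0}q(z)\le\varepsilon$. Call the edges between $A$ and $A^c$ *cross edges*, and call them *long* if their length exceeds $\rho_0$. By (3), the cross edges that are not long have weight $O(R^{d-1})=o(a_k)$.

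Let $\omega_0$ be the configuration with all cross edges removed. Call a cluster of $\omega_0$ *small* if it has at most $m$ vertices. Let $\mathcal F$ be the set of cross edges with neither endpoint in a small cluster. The configurations in $A$ and in $A^c$ are independent, so
$$\mathbb EJ(\mathcal F)\le(\theta+\varepsilon)^2J(A,A^c).$$
By Markov's inequality and Lemma 4(c), with probability at least $\varepsilon/3$ both of the following hold:

* $J(\mathcal F)\le(1+\varepsilon)(\theta+\varepsilon)^2J(A,A^c)$;
* $\omega_0$ has a cluster $\Gamma_0\subset A$ with at least $k$ vertices.

Condition on such an $\omega_0$, and impose two decreasing requirements on the cross edges:

1. All edges of $\mathcal F$, and all cross edges that are not long, are closed.
2. No small cluster is incident to two open long cross edges.

For a small cluster $\Gamma$, let $w_\Gamma\le\varepsilon$ be the sum of $q$ over its long cross edges. Apply Harris's inequality to the events that a given pair of such edges is not both open. Using $1-t\ge e^{-2t}$ for small $t\ge0$, the second requirement has probability at least
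$$\exp\Big(-\sum_\Gamma w_\Gamma^2\Big)\ge\exp\big(-2\varepsilon J(A,A^c)\big).$$

Under both requirements, each open cross edge at $\Gamma_0$ leads to a small cluster with no other open cross edge. There are almost surely finitely many such edges. So the full cluster of $\Gamma_0$ is finite. By Harris's inequality and translation invariance,
$$|A|\;\mathbb P(k\le|\mathcal C(0)|<\infty)\ge\frac\varepsilon3\exp\Big(-\big[(1+\varepsilon)(\theta+\varepsilon)^2+2\varepsilon\big]J(A,A^c)-o(a_k)\Big).$$
Insert (16) and let $\varepsilon\to0$. The resulting constant is $\theta^2\cdot\theta^{\alpha-2}\sigma=\theta^\alpha\sigma$, which matches the upper bound. ∎
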